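\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ME}{\mathcal{ME}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Universality of blow-up for supercritical gKdV equations]{UNIVERSALITY OF SELF-SIMILAR BLOW-UP FOR SLIGHTLY $L^2$-SUPERCRITICAL GENERALIZED KDV EQUATIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the gKdV equations $\partial_tu+(u_{xx}+u|u|^{p-1})_x=0$ for $p>5$ close to $5$. We consider all $H^1$ data whose scale invariant size exceeds that of the ground state by at most a small constant independent of $p$. We prove that the solution either is global and bounded in $H^1$, or blows up in finite time and converges after rescaling to the exact self-similar profile of H.~Koch. Blow-up occurs for all such nonzero data with nonpositive energy, and more generally on the unstable side of the ground state threshold. In particular, the solitary waves are unstable by blow-up.
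\end{abstract}

\maketitle

\section{Introduction}

\subsection{Setting of the problem}
This paper concerns the Cauchy problem
\begin{equation}\label{CP}
\begin{cases}
\partial_tu+(u_{xx}+f(u))_x=0,\quad (t,x)\in[0,T)\times\R,\\
u(0)=u_0\in H^1(\R),
\end{cases}
\end{equation}
with $f(u)=u|u|^{p-1}$ and $p>5$. It is locally well-posed in $H^1$, with persistence of regularity \cite{Ka,KPV,S}. If the maximal time $T$ is finite, then $\|u_x(t)\|_{L^2}\to\infty$ as $t\to T$. With $F(u)=|u|^{p+1}/(p+1)$, the flow preserves
$$M(u)=\int u^2,\qquad E(u)=\int\frac12u_x^2-F(u).$$
The scaling $u\mapsto\lambda^{\alpha}u(\lambda^3t,\lambda x)$ preserves the equation and the $\dot H^\sigma$ norm, where
$$\alpha=\frac2{p-1},\qquad\sigma=\frac12-\alpha>0.$$
It also preserves the quantities
$$\cS(u)=\|u\|_{L^2}^{1-\sigma}\|u_x\|_{L^2}^{\sigma},\qquad \ME(u)=E(u)M(u)^{\frac{1-\sigma}{\sigma}}=\frac{E(u)}{\|u_x\|_{L^2}^2}\,\cS(u)^{\frac2\sigma}.$$

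Let $Q_p$ be the positive even $H^1$ solution of $Q_p''-Q_p+Q_p^p=0$, and write $Q=Q_5$. Then $Q_p(x-t)$ is a solitary wave and $E(Q_p)=\sigma\|Q_p'\|_{L^2}^2$. The sharp Gagliardo-Nirenberg inequality \cite{W} reads
\begin{equation}\label{GN}
E(u)\geq\|u_x\|_{L^2}^2\Big(\frac12-\alpha\Big(\frac{\cS(u)}{\cS(Q_p)}\Big)^{p-1}\Big).
\end{equation}
Hence, if $\ME(u_0)<\ME(Q_p)$, the difference $\cS(u(t))-\cS(Q_p)$ never vanishes. When it is negative the solution is global \cite{FLP}. When it is positive one expects blow-up, but no analogue of the virial argument for the Schr\"odinger equation is known for \eqref{CP}.

\subsection{On the supercritical problem}
For $p=5$ and mass slightly above $M(Q)$, much is known. Negative energy solutions blow up in finite or infinite time (F.~Merle \cite{M}), and in finite time if the data decay on the right (Y.~Martel and F.~Merle \cite{MM3}). The blow-up profile is always $Q$ \cite{MM2}. For decaying data, Y.~Martel, F.~Merle and P.~Rapha\"el \cite{MMR1} classified the flow near $Q$. Without decay there is a continuum of blow-up rates, as well as growth in infinite time \cite{MMR3,MP}.

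For $p>5$, the solitary waves are orbitally unstable \cite{BSS}, and their local invariant manifolds were constructed in \cite{C,JLZ}. These works do not determine what a solution does after it leaves the solitary wave. Numerical experiments, going back to J.~Bona, V.~Dougalis, O.~Karakashian and W.~McKinney \cite{BDKM}, suggest that the instability ends in a self-similar singularity with a universal profile. See also \cite{DM,KP}, and \cite{CK} for a formal normal form and a numerical spectral study.

Two rigorous steps have been made for $p$ close to $5$. H.~Koch \cite{K} found a number $b_c\sim p-5$ and a positive solution $V\in\dot H^1\cap L^{p+1}$, close to $Q_p$ but not in $L^2$, of
\begin{equation}\label{PF}
b_c(\alpha V+yV')+(V''-V+V^p)'=0.
\end{equation}
It gives the exact solutions
\begin{equation}\label{SS}
u_V(t,x)=\frac1{\lambda^*(t)^{\alpha}}V\Big(\frac{x-x^*}{\lambda^*(t)}+\frac1{b_c}\Big),\qquad\lambda^*(t)=\sqrt[3]{3b_c(T-t)}.
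\end{equation}
Y.~Lan \cite{L1} then proved that $H^1$ data within $O(b_c^{15})$ of a truncated profile blow up at the self-similar rate. This parallels the work \cite{MRS} on the Schr\"odinger equation, for which asymptotic stability was later obtained by Z.~Li \cite{Li}. In \cite{L1} the rescaled solution is shown to stay near $Q_p$, but not to converge.

Three questions are left open. Is $V$ the asymptotic profile? Can other singularities form near the ground state, as they do for $p=5$? Do negative energy solutions and perturbed solitary waves blow up? We answer them for $p$ close to $5$.

\subsection{Statement of the results}
Let $X=\dot H^{1/4}\cap\dot H^1\subset L^4\cap L^\infty$.

\begin{theorem}[Classification of blow-up]\label{MT}
There exist $p^*>5$ and $\delta^*>0$ with the following property. Let $5<p<p^*$, and let $u_0\in H^1$ satisfy
\begin{equation}\label{H}
\cS(u_0)<\|Q\|_{L^2}+\delta^*.
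\end{equation}
Then exactly one of the following holds.

\smallskip
\noindent{\rm(Global)} $T=+\infty$, and $\|u_x(t)\|_{L^2}\leq\exp(\sigma^{-3/4})\|u_0'\|_{L^2}$ for all $t\geq0$.

\smallskip
\noindent{\rm(Blow-up)} $T<+\infty$ and, after possibly replacing $u$ by $-u$, there is $x^*\in\R$ such that
\begin{equation}\label{CV}
u(t,x)=\frac1{\lambda^*(t)^{\alpha}}\big[V+\e^*(t)\big]\Big(\frac{x-x^*}{\lambda^*(t)}+\frac1{b_c}\Big),\qquad\|\e^*(t)\|_X=O\big((T-t)^{\frac1{60}}\big)
\end{equation}
as $t\to T$, with $\lambda^*$ given by \eqref{SS}.

\smallskip
The data satisfying \eqref{H} and {\rm(Blow-up)} form an open subset of $H^1$. Moreover, there are constants $(c_+,c_-)\neq(0,0)$ and $C_V>0$, depending only on $p$, such that in this case:
\begin{enumerate}
\item $u(t)$ has a limit $u^*$ in $L^2$ as $t\to T$, and
$$r^\alpha u^*(x^*+rx)\to(c_+\mathbf 1_{x>0}+c_-\mathbf 1_{x<0})|x|^{-\alpha}\quad\text{in }L^2_{\loc}(\R)\text{ as }r\to0^+;$$
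\item $\|u(t)\|_{\dot H^\sigma}^2=C_V|\log(T-t)|+O(1)$ as $t\to T$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Global solutions near the ground state]\label{MT2}
In the setting of Theorem \ref{MT}, assume that $u_0\neq0$, that $T=+\infty$, and that $E(u_0)\leq\delta^*\|u_x(t)\|_{L^2}^2$ for all $t\geq0$. Then there are $\lambda_\infty>0$ and $x(t)$ such that
$$\lambda_\infty^\alpha u(t,\lambda_\infty\cdot+x(t))\rightharpoonup\pm Q_p\quad\text{in }H^1\text{ as }t\to+\infty,$$
and $\ME(u_0)\geq\ME(Q_p)$.
\end{theorem}

\begin{corollary}[Blow-up criterion and strong instability]\label{COR}
In the setting of Theorem \ref{MT}, assume that $\ME(u_0)<\ME(Q_p)$. Then {\rm(Blow-up)} holds if and only if $\cS(u_0)>\cS(Q_p)$. In particular it holds:
\begin{enumerate}
\item for every $u_0\neq0$ satisfying \eqref{H} and $E(u_0)\leq0$;
\item for $u_0=\theta Q_p$ with $1<\theta<1+\delta^*/(2\|Q\|_{L^2})$.
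\end{enumerate}
\end{corollary}

\begin{remark}
The constant $\delta^*$ does not depend on $p$. Theorem \ref{MT} assumes no decay, no sign of the energy, and no closeness of $u_0$ to a given function. In contrast with the case $p=5$, there is thus a single blow-up rate and no growth in infinite time under \eqref{H}.
\end{remark}

\begin{remark}
The data of \cite{L1} satisfy \eqref{H}, so the solutions constructed there converge to $V$. The asymptotic stability of $V$ holds without any bound on the mass; see Proposition \ref{STAB}.
\end{remark}

\begin{remark}
Some restriction like \eqref{H} is needed in Theorem \ref{MT}, since larger solutions may blow up at several points \cite{L2}. Our method is perturbative in $p-5$ and does not give the optimal $\delta^*$. We do not address scattering in the case (Global).
\end{remark}

\subsection{Notation}
We write $(\cdot,\cdot)$ for the $L^2$ pairing, $\|\cdot\|_q$ for the $L^q$ norm, $\la y\ra=\sqrt{1+y^2}$, and
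$$\Lambda=\alpha+y\partial_y,\qquad\Lambda_0=\tfrac12+y\partial_y,\qquad L=-\partial_y^2+1-5Q^4.$$
Recall that $Q=3^{1/4}\cosh^{-1/2}(2y)$, $\|Q'\|_2^2=\frac12M(Q)$, $LQ'=0$ and $L\Lambda_0Q=-2Q$. Set
$$\Phi(y)=\frac2\pi\arctan(e^{y/12}),\qquad\|h\|_{\loc}^2=\int h^2\Phi'.$$
Then $\Phi\sim\min(1,e^{y/12})$, $\Phi'\sim e^{-|y|/12}$ and $|\Phi'''|\leq\Phi'/144$. We fix $\nu=\frac1{400}$ and put $\|h\|_{H^k_\nu}=\|e^{\nu y}h\|_{H^k}$.

Unless stated otherwise, $c$, $C$ and the implicit constants are universal. The symbol $o(\cdot)$ refers to the limit $p\to5$. A small constant $\delta$ is fixed first, then $\delta^*$, and $p^*$ last.

\subsection{Strategy of the proof}
\subsubsection{The slow mode (Sections 2 and 3)}
In rescaled variables, $Q_p$ and $V$ are both stationary. Near the origin, every direction but one is either removed by modulation or damped at a rate of order one. We measure this in the exponentially weighted spaces of R.~Pego and M.~Weinstein \cite{PW}. The coordinate $a$ in the remaining direction obeys
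\begin{equation}\label{law}
a_s\approx-2a(a+b_c),
\end{equation}
where $a=0$ corresponds to $V$ and $a\approx-b_c$ to $Q_p$. This law contains those of \cite{MMR1} and \cite{L1} as limiting cases; compare the formal analysis in \cite{CK}. We derive it with an error that is \emph{linear} in the radiation at distance $R$.

\subsubsection{Monotonicity formulas (Sections 4 and 5)}
The monotonicity of the mass, in the spirit of \cite{MM1}, makes the local distance to $Q_p$ square integrable in time, uniformly in $p$. As in \cite{L1}, the monotonicity of the energy controls the radiation on the right. As in \cite{MRS}, low frequencies are controlled in a homogeneous Sobolev norm above the critical one. These estimates lose powers of $\sigma$, but they act back on \eqref{law} only through a factor $e^{-\nu R}$. Taking $R=|\log\sigma|^2$ gives asymptotic stability, with no spectral analysis at $V$.

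\subsubsection{End of the proof (Section 6)}
While the gradient grows by a factor $\exp(\sigma^{-3/4})$, the rescaled mass hardly changes. In this range of scales we find a long time interval with little dissipation. On it, the conservation of energy keeps $a$ away from $-b_c$, and \eqref{law} drives the solution into the basin of attraction of $V$.

\section{The self-similar profile and the decomposition of the flow}

\subsection{The self-similar profile}
We use the following facts about $V$. Put $\tau(y)=\mathbf 1_{y<0}+e^{-c/\sigma}$.

\begin{proposition}[H. Koch \cite{K}]\label{KO}
For $p>5$ close to $5$, there exist $b_c\sim\sigma$ and a smooth positive solution $V$ of \eqref{PF} such that $(V,Q_p')=0$ and
\begin{gather*}
|V^{(k)}(y)|\lesssim e^{-|y|/10}+\sigma^{1+k}\la\sigma y\ra^{-\alpha-k}\tau(y),\qquad0\leq k\leq3,\\
|V(y)-Q_p(y)|\lesssim\sigma\big(e^{-|y|/10}+\tau(y)\big).
\end{gather*}
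\end{proposition}

This is contained in Theorems 2 and 3 and Propositions 12 and 15 of \cite{K}. We use the orientation and the form of the estimates given in \cite[Proposition 2.1 and Remark 2.3]{L1}.

In particular $|V^{(k)}|\lesssim\la y\ra^{-\alpha-k}$. The part of $V$ located on $|y|\sim2^j$ has $\dot H^{1/4}$ norm $O(2^{j(\sigma-1/4)})$. Hence $V$, and likewise $V'$ and $\Lambda V$, are $O(1)$ in $X$.

By \cite[Proposition 2.2]{MMR1}, there is a smooth bounded function $P$ with
$$(LP)'=\Lambda_0Q,\qquad(P,Q')=0,\qquad P(-\infty)=\tfrac12\|Q\|_1,\qquad c_0:=(P,Q)=\tfrac1{16}\|Q\|_1^2.$$
It is $O(e^{-y/2})$ for $y>0$, and its derivatives are $O(e^{-|y|/2})$. Multiplying its equation by $P$ gives
\begin{equation}\label{PID}
(P,\Lambda_0Q)+10(Q^3Q',P^2)=-\tfrac12P(-\infty)^2=-2c_0.
\end{equation}
The functions $P,\Lambda_0Q,Q'$ are linearly independent on $(-1,1)$: apply $\partial_yL$ and use parity. So we can fix $Z_1,Z_2\in C_c^\infty(-1,1)$ with
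$$(Z_1,\Lambda_0Q)=(Z_2,Q')=1,\qquad(Z_1,Q')=(Z_2,\Lambda_0Q)=(Z_1,P)=(Z_2,P)=0.$$

\begin{lemma}\label{VS}
There are $\rho=1+o(\sigma)$ and $y_1=o(\sigma)$ such that $V_*=\rho^\alpha V(\rho\,\cdot+y_1)$ satisfies $(V_*-Q_p,Z_j)=0$ for $j=1,2$. Set $b=\rho^3b_c$ and $\gamma_*=\rho^2(1-b_cy_1)-1=o(\sigma)$. Then
\begin{gather}
(V_*''+f(V_*))'-(1+\gamma_*)V_*'+b\Lambda V_*=0,\label{PF2}\\
\|V_*-Q_p\|_\infty\lesssim\sigma,\qquad\|V_*-Q_p-bP\|_{\loc}=o(\sigma).\label{EXP}
\end{gather}
\end{lemma}

\begin{proof}
The function $v=(V-Q_p)/b_c$ is uniformly bounded. It solves $(v''-v+qv)'=-\Lambda V$, where $q=\int_0^1f'(Q_p+\theta b_cv)d\theta\to5Q^4$. So it is precompact in $C^1_{\loc}$ as $p\to5$. Any limit $v_0$ is bounded, tends to $0$ at $+\infty$, is orthogonal to $Q'$, and solves $(Lv_0)'=\Lambda_0Q$. Then $L(v_0-P)$ is constant, and the behavior at $+\infty$ forces this constant to vanish. Thus $v_0=P$, and $\|v-P\|_{\loc}\to0$.

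In particular $(V-Q_p,Z_j)=o(\sigma)$, and the inverse function theorem provides $\rho$ and $y_1$. We get \eqref{PF2} from \eqref{PF}, and \eqref{EXP} from $\|V_*-V\|_\infty=o(\sigma)$.
\end{proof}

In the sequel $(W,b_W,\gamma_W)$ stands for either $(Q_p,0,0)$ or $(V_*,b,\gamma_*)$. In both cases
\begin{equation}\label{WB}
|W^{(k)}(y)|\lesssim e^{-|y|/11}+\sigma^{1+k}\la\sigma y\ra^{-\alpha-k}\tau(y),\qquad0\leq k\leq3.
\end{equation}

\subsection{Decomposition of the flow}
We say that $u$ is \emph{decomposed} on a time interval if there are $C^1$ functions $\lambda(t)>0$ and $x(t)$ such that
$$u(t,x)=\frac1{\lambda^\alpha}U\Big(s,\frac{x-x(t)}{\lambda}\Big),\qquad\frac{ds}{dt}=\frac1{\lambda^3},\qquad(U-Q_p,Z_j)=0\quad(j=1,2),$$
and $\|U-Q_p\|_\infty$ is below a small universal constant. By the implicit function theorem, a decomposition continues as long as $u$ exists and this norm stays small. We always write
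$$w=U-Q_p,\qquad\beta=-\frac{\lambda_s}\lambda,\qquad\gamma=\frac{x_s}\lambda-1.$$

\begin{lemma}\label{VAR}
Given a small $\delta>0$, the following holds if $\delta^*$ and $p-5$ are small enough. Suppose that $u\neq0$, and that on some time interval
$$\cS(u(t))\leq\|Q\|_2+2\delta^*,\qquad E(u_0)\leq\delta^*\|u_x(t)\|_2^2.$$
Then $u$ or $-u$ is decomposed on this interval, with $\|w\|_{H^1}\leq\delta$.
\end{lemma}

\begin{proof}
Let $v_n\neq0$ satisfy these two inequalities with $p_n\to5$ and $\delta_n^*\to0$. Rescale so that $\|v_n'\|_2=\|Q'\|_2$. Then $\limsup\|v_n\|_2\leq\|Q\|_2$. Since $|F(t)-t^6/6|\lesssim\sigma t^2$ for bounded $t$, we also have $\limsup\int(\frac12v_n'^2-\frac16v_n^6)\leq0$. By the variational characterization of $Q$ (see \cite[Lemma 1]{M}), $\pm v_n(\cdot+x_n)\to Q$ in $H^1$ for suitable signs and $x_n$.

So each $u(t)$ is as close as we wish to $\pm Q_p$ in $H^1$, up to scaling and translation. The sign is constant by continuity, and the usual modulation argument \cite{MM1,M} concludes.
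\end{proof}

Put $\e=U-W$, $\tilde\beta=\beta-b_W$ and $\tilde\gamma=\gamma-\gamma_W$. Then $(\e,Z_j)=0$ and
\begin{equation}\label{EQ}
\e_s+(\e_{yy}+g)_y-(1+\gamma)\e_y+\beta\Lambda\e=m:=-\tilde\beta\Lambda W+\tilde\gamma W'.
\end{equation}
Here and below,
$$g=f(W+\e)-f(W),\quad\tilde g=g-f'(W)\e,\quad G=F(W+\e)-F(W)-f(W)\e.$$
Since $W$ and $\e$ are bounded,
\begin{equation}\label{NL}
\begin{gathered}
|g|\lesssim W^{p-1}|\e|+|\e|^5,\qquad0\leq G\lesssim W^{p-1}\e^2+\e^6,\\
|\tilde g|\lesssim W^3\e^2+|\e|^5,\qquad|g_y|\lesssim(W^4+\e^4)|\e_y|+|W'\e|.
\end{gathered}
\end{equation}

Suppose that $\|w\|_{H^1}\leq\delta$ on an interval $J$. Since $\lambda^{2\sigma}M(U)=M(u_0)$,
\begin{equation}\label{MASS}
\sigma|\log\lambda(s)-\log\lambda(s')|\lesssim\delta\qquad\text{for }s,s'\in J.
\end{equation}
With $W=Q_p$ we have $E(U)=E(Q_p)-(w,Q_p)+\frac12\|w_y\|_2^2-\int G$. Also $\int w^6\lesssim\delta^4\|w_y\|_2^2$. Hence
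\begin{equation}\label{ENER}
E(Q_p)+\tfrac14\|w_y\|_2^2\leq E(U)+(w,Q_p)+C\|w\|_{\loc}^2,\qquad E(U)=\lambda^{2-2\sigma}E(u_0).
\end{equation}

The relations \eqref{KI}, \eqref{EI} and \eqref{LF} below are computed for $H^4$ solutions. Once integrated in time, they involve only quantities that are continuous on $H^1$. They therefore extend to $H^1$ solutions by approximation of the data.

\section{Modulation equations}

The following property of the linearized critical flow is proved in Appendix A.

\begin{lemma}\label{LIN}
There are a quadratic form $\mathcal N$ on $H^0_\nu$ and $\mu_0>0$ such that:
\begin{enumerate}
\item If $(\eta,Z_1)=(\eta,Z_2)=0$, then $\mathcal N(\eta)\sim\|\eta-c_0^{-1}(\eta,Q)P\|_{H^0_\nu}^2$.
\item If $\eta\in C(J,H^1_\nu)$ solves $\eta_s=(L\eta)_y+m_1(s)\Lambda_0Q+m_2(s)Q'+h$, with $m_1,m_2$ continuous and $h\in C(J,H^{-1}_\nu)$, then
$$\frac d{ds}\mathcal N(\eta)+\mu_0\mathcal N(\eta)\leq C\|h\|_{H^{-1}_\nu}^2.$$
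\end{enumerate}
\end{lemma}

Pairing \eqref{EQ} with $Z_1$ and $Z_2$ gives
\begin{gather}
|\tilde\beta|+|\tilde\gamma|\lesssim\|\e\|_{L^2(-1,1)},\label{MOD1}\\
|\tilde\beta+(\e,LZ_1')|+|\tilde\gamma-(\e,LZ_2')|\lesssim(\sigma+\|\e\|_\infty)\|\e\|_{\loc}.\label{MOD2}
\end{gather}
Note that $(P,LZ_1')=-1$ and $(P,LZ_2')=0$. For $R\geq2$ we define the slow mode and the exterior radiation by
$$a=\frac{(\e,Q_p)}{c_0},\qquad\cX^2=\sum_\pm e^{\pm2\nu R}\int_{\pm y>R}(\e^2+\e_y^2)\,\Phi'(y\mp R)\,dy.$$

\begin{proposition}\label{MOD}
There are universal constants $\vartheta,\mu,C_0>0$ with the following property. Assume that on $[s_1,s_2]$
\begin{equation}\label{SM}
e^{-R/2}+R\big(\sigma^{1/2}+\|\e(s)\|_\infty\big)\leq\vartheta,
\end{equation}
and set
$$\Xi(s)^2=\cX(s)^2+\int_{s_1}^se^{-\mu(s-s')}\cX(s')^2ds'+e^{-\mu(s-s_1)}e^{2\nu R}\|\e(s_1)\|_\infty^2.$$
Then on $[s_1,s_2]$:
\begin{enumerate}
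\item $\|\e\|_{\loc}\lesssim|a|+\Xi$ and $|\tilde\beta-a|\leq\frac15|a|+C_0\Xi$.
\item If $W=Q_p$, then
\begin{equation}\label{ODE1}
\frac d{ds}\big(c_0a+\sigma M(Q_p)\log\lambda\big)\leq-c_0a^2+C_0\Xi^2.
\end{equation}
\item If $W=V_*$, then at almost every time where $a\geq-b/4$ and $\Xi\leq b$,
\begin{equation}\label{ODE2}
\frac d{ds}|a|\leq-(|a|+b)(|a|-C_0\Xi).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
The implicit constants in this proof do not depend on $\vartheta$ or $R$.

\smallskip\noindent{\bf Step 1.} {\it The equation of $a$.}
Pair the equation of $w$ with $Q_p$. Writing $\mathbf w=(w,\beta,\gamma)$, we find
\begin{equation}\label{AEQ}
\frac d{ds}(w,Q_p)=\sigma M(Q_p)\beta+\cB(\mathbf w),
\end{equation}
where
$$\cB(\mathbf w)=\beta\big(w,(\Lambda+2\sigma)Q_p\big)-\gamma(w,Q_p')+\big(f(Q_p+w)-f(Q_p)-f'(Q_p)w,Q_p'\big).$$
Let $|\mathbf w|=\|w\|_{\loc}+|\beta|+|\gamma|$. The quadratic form
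$$\cB_0(\mathbf w)=\beta(w,\Lambda_0Q)-\gamma(w,Q')+10(Q^3Q',w^2)$$
is bounded for this norm. By \eqref{PID}, $\cB_0(\mathbf P)=-2c_0$ for $\mathbf P=(P,1,0)$. Taylor's formula gives
\begin{equation}\label{TAY}
|(\cB-\cB_0)(\mathbf w)-(\cB-\cB_0)(\bar{\mathbf w})|\lesssim(\sigma+\|w\|_\infty+\|\bar w\|_\infty)(|\mathbf w|+|\bar{\mathbf w}|)|\mathbf w-\bar{\mathbf w}|.
\end{equation}

Let $\mathbf w_W=(W-Q_p,b_W,\gamma_W)$. It vanishes if $W=Q_p$, and equals $b\mathbf P+o(b)$ if $W=V_*$. The identity \eqref{AEQ} also holds for the stationary solution $V_*$, so $\sigma M(Q_p)b+\cB(\mathbf w_{V_*})=0$. This gives
\begin{equation}\label{BC}
\sigma M(Q_p)=2c_0b+o(\sigma),\qquad E(Q_p)=c_0b+o(\sigma).
\end{equation}
In both cases we therefore have
\begin{equation}\label{AEQ2}
c_0a_s=\sigma M(Q_p)\tilde\beta+\cB(\mathbf w)-\cB(\mathbf w_W),\qquad\text{and so}\quad|a_s|\lesssim\vartheta\|\e\|_{\loc}.
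\end{equation}

\smallskip\noindent{\bf Step 2.} {\it The damped directions.}
Let $\chi$ be a cut-off equal to $1$ on $[-R,R]$ and supported in $[-R-1,R+1]$, with bounded derivatives. Then $\eta=\chi\e$ is orthogonal to $Z_1,Z_2$. It solves $\eta_s=(L\eta)_y-\tilde\beta\Lambda_0Q+\tilde\gamma Q'+h$, with
\begin{align*}
h={}&3(\chi'\e_y)_y+(\chi'''-\chi'+5Q^4\chi')\e\\
&-\chi(g-5Q^4\e)_y+\chi(\gamma\e_y-\beta\Lambda\e)\\
&-\tilde\beta(\chi\Lambda W-\Lambda_0Q)+\tilde\gamma(\chi W'-Q').
\end{align*}
The first line is $O(\cX)$ in $H^{-1}_\nu$. In the second line we move $\chi$ and $y$ inside the derivative, and use $|g-5Q^4\e|\lesssim\vartheta|\e|$ and $|\gamma|+R|\beta|\lesssim\vartheta$. For the third line, note that $|W-Q|\lesssim\sigma$ everywhere, and that $|W-Q|\lesssim e^{-y/11}+e^{-c/\sigma}$ for $y>0$. Since $R\leq\sigma^{-1/2}$, both brackets are $O(\sigma^{1/2}+e^{-R/2})$ in $H^{-1}_\nu$. Together with \eqref{MOD1}, this yields
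$$\|h\|_{H^{-1}_\nu}\lesssim\vartheta\|\eta\|_{H^0_\nu}+\cX.$$

Let $n^2=\mathcal N(\eta)$. We have $\|(1-\chi)\e\|_{\loc}\lesssim\cX$ and $|c_0a-(\eta,Q)|\lesssim\sigma\|\e\|_{\loc}+\cX$. So Lemma \ref{LIN} implies
\begin{gather*}
\|\eta\|_{H^0_\nu}+\|\e\|_{\loc}\lesssim|a|+n+\cX,\qquad\|\e-aP\|_{\loc}\lesssim\vartheta|a|+n+\cX,\\
(n^2)_s+2\mu n^2\leq C_1(\vartheta^2a^2+\cX^2),\qquad\mu=\mu_0/4.
\end{gather*}
Put $Y=n^2-2C_1\mu^{-1}\vartheta^2a^2$. By \eqref{AEQ2}, $|(a^2)_s|\lesssim\vartheta(a^2+n^2+\cX^2)$. Hence $Y_s+\mu Y\leq C\cX^2$ if $\vartheta$ is small. As $Y(s_1)\leq Ce^{2\nu R}\|\e(s_1)\|_\infty^2$, we obtain $n\lesssim\vartheta|a|+\Xi$. With \eqref{MOD2}, this gives
\begin{equation}\label{SL}
|\mathbf w-\mathbf w_W-a\mathbf P|\lesssim\vartheta|a|+\Xi,
\end{equation}
and (1) follows.

\smallskip\noindent{\bf Step 3.} {\it Conclusion.}
If $W=Q_p$, then \eqref{TAY} and \eqref{SL} give $\cB(\mathbf w)=-2c_0a^2+O(\vartheta a^2+|a|\Xi+\Xi^2)$. So \eqref{AEQ} implies (2).

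If $W=V_*$ and $\Xi\leq b$, the same estimates give
$$\cB(\mathbf w)-\cB(\mathbf w_W)=-2c_0(2ab+a^2)+O\big((|a|+b)(\vartheta|a|+\Xi)\big),$$
once $p$ is close enough to $5$. We insert this, \eqref{BC} and \eqref{SL} into \eqref{AEQ2}. For $\vartheta$ small,
$$|a_s+2a(a+b)|\leq(|a|+b)\big(\tfrac15|a|+C_0\Xi\big).$$
Since $a+b\geq\frac35(|a|+b)$ when $a\geq-b/4$, we get (3).
\end{proof}

\section{Monotonicity of the mass}

In this section $W=Q_p$, so that $\e=w$. For $z\in\R$ we put
$$K_z(s)=\int(w^2+w_y^2)\,\Phi'(y-z)\,dy.$$

\begin{proposition}\label{DIS}
Let $\delta$ be small, and assume that $\|w\|_{H^1}\leq\delta$ on a compact interval $J$. Then $\|w\|_{\loc}^2$ is Lipschitz on $J$ with a universal constant, and
\begin{gather}
\int_JK_z\,ds\lesssim\delta^2+\big(\min(1,e^{-z/12})+\delta^2\la z\ra^2\big)\int_J\|w\|_{\loc}^2ds,\label{KATO}\\
\int_J\|w\|_{\loc}^2ds\lesssim\delta.\label{DISS}
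\end{gather}
\end{proposition}

\begin{proof}
Let $\phi$ be a smooth bounded weight whose derivatives decay exponentially. We have $wg_y=(wg-G)_y+\tilde gQ_p'$. So \eqref{EQ} gives
\begin{equation}\label{KI}
\begin{split}
\Big(\frac d{ds}-2\sigma\beta\Big)\int\phi w^2={}&-3\int\phi'w_y^2-\int\big((1+\gamma-\beta y)\phi'-\phi'''\big)w^2\\
&+2\int\phi'(wg-G)+2\int\phi\,(wm-\tilde gQ_p').
\end{split}
\end{equation}
For $\phi=\Phi'$ the right-hand side is bounded, which proves the Lipschitz bound.

Now take $\phi=\Phi(\cdot-z)$. Then $\phi'\lesssim\phi\lesssim\min(1,e^{-z/12})e^{|y|/12}$. By \eqref{NL} and \eqref{MOD1}, the second line of \eqref{KI} is at most
$$C\delta^4\int\phi'w^2+C\min(1,e^{-z/12})\|w\|_{\loc}^2.$$
Moreover,
$$\int|\beta y|\phi'w^2\leq\frac14\int\phi'w^2+\beta^2\int y^2\phi'w^2\leq\frac14\int\phi'w^2+C\delta^2\la z\ra^2\|w\|_{\loc}^2.$$
We multiply \eqref{KI} by $\lambda^{2\sigma}$, integrate over $J$, and use \eqref{MASS}. This proves \eqref{KATO}.

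Finally we apply Proposition \ref{MOD} with a large constant $R$. The condition \eqref{SM} holds if $\delta$ and $\sigma$ are small in terms of $R$. Since $4\nu<\frac1{12}$, \eqref{KATO} with $z=\pm R$ gives
$$\int_J\Xi^2\lesssim e^{2\nu R}\delta^2+\big(e^{-2\nu R}+\delta^2R^2e^{2\nu R}\big)\int_J\|w\|_{\loc}^2.$$
On the other hand, by \eqref{ODE1} and \eqref{MASS},
$$\int_J\|w\|_{\loc}^2\lesssim\int_J(a^2+\Xi^2)\lesssim\delta+\int_J\Xi^2.$$
Choosing first $R$ large and then $\delta$ small, we obtain \eqref{DISS}.
\end{proof}

\section{Monotonicity of the energy}

Let $\mathfrak e=\frac12\e_y^2-G$, and introduce
$$\mathsf D=\partial_s-(1+\gamma-\beta y)\partial_y,\qquad j=-\e_{yy}-g,\qquad\Omega=\beta\Lambda W-(1+\gamma)W'.$$
Then $(\mathsf D+\alpha\beta)\e=j_y+m$ and $(\mathsf D+\alpha\beta)W=\Omega$. The function $G$ is homogeneous of degree $p+1$ in $(W,\e)$, with partial derivatives $(\tilde g,g)$. Since $\alpha(p+1)=2\alpha+2$,
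$$\big(\mathsf D+(2\alpha+2)\beta\big)\mathfrak e=\big(\e_yj_y+\tfrac12j^2\big)_y+\e_ym_y-gm-\tilde g\Omega.$$
Let $\phi$ be either $1$ or a translate of $\Phi$. We integrate against $\phi$ and discard the term $-\int\phi'(\e_{yy}^2+\frac12j^2)\leq0$. This gives
\begin{equation}\label{EI}
\begin{split}
\Big(\frac d{ds}+(2-2\sigma)\beta\Big)\int\phi\,\mathfrak e\leq{}&-\int(1+\gamma-\beta y)\phi'\mathfrak e+\frac12\int\phi'''\e_y^2+\int\phi'\e_yg_y\\
&+\int\phi\,(\e_ym_y-gm-\tilde g\Omega).
\end{split}
\end{equation}

\subsection{The radiation on the right}
The next lemma is a version of \cite[Lemma 4.1]{L1} in which all the errors are at least quadratic in $\e$.

\begin{lemma}\label{RIGHT}
Let $|\log\sigma|^2\leq R\leq|\log\sigma|^3$, $\phi=\Phi(\cdot-R/2)$ and $\cR=\int\phi\,\mathfrak e$. If $\|\e\|_\infty\leq\sigma^{1/100}$ and $\|\e\|_X\leq1$, then
\begin{gather}
0\leq\frac12\int\phi\e_y^2-\cR\leq C\int\phi\e^6+Ce^{-R/25}\|\e\|_X^2,\label{R1}\\
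\cR_s+(2-2\sigma)\beta\cR\leq C\int\phi'\e^6+Ce^{-R/25}\|\e\|_X^2.\label{R2}
\end{gather}
\end{lemma}

\begin{proof}
Put $W_0=W+\la y\ra|W'|$ and $W_1=|W'|+\la y\ra|W''|$. We have $\phi'\lesssim\phi\lesssim\min(1,e^{(2y-R)/25})$, and $\frac2{25}<\frac1{11}$. So \eqref{WB} gives
$$\|\phi W_0\|_4+\|\phi W_0\|_\infty+\|\phi W_1\|_2\lesssim e^{-R/25}.$$
By \eqref{MOD1}, $|m|\lesssim\|\e\|_XW_0$, $|m_y|\lesssim\|\e\|_XW_1$ and $|\Omega|\lesssim W_0$. Recall that $W$ and $\e$ are bounded in $L^4$. By \eqref{NL} and H\"older's inequality,
$$\int\phi\Big(W^4(\e^2+\e_y^2)+|W'\e\e_y|+|\e_ym_y|+|gm|+|\tilde g\Omega|\Big)\lesssim e^{-R/25}\|\e\|_X^2.$$
This proves \eqref{R1}, and it controls the second line of \eqref{EI}.

Consider the first line of \eqref{EI}. For $|y|\geq2R$ we have $\la y\ra\phi'\lesssim e^{-R/25}$, so this region contributes $O(e^{-R/25}\|\e\|_X^2)$. For $|y|\leq2R$ we have $|\gamma-\beta y|\leq\frac12$. Up to the terms just estimated, the integrand there is at most
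$$\Big(-\frac14+\frac1{288}+C\|\e\|_\infty^4\Big)\phi'\e_y^2+C\phi'\e^6\leq C\phi'\e^6.$$
This proves \eqref{R2}.
\end{proof}

\subsection{The global norms}

\begin{lemma}\label{GLOB}
There is a universal constant $c_1>0$ with the following property. Let $W=V_*$ and $\omega(s)=\omega_0e^{-\kappa b(s-s_1)}$, where $0<\omega_0\leq\sigma^2$ and $0\leq\kappa\leq\frac1{20}$. Assume that on $[s_1,s_2]$
$$\|\e\|_\infty\leq\sigma^{1/100},\qquad\|\e\|_{\loc}\leq\omega,\qquad\int\e^6\leq c_1\|\e_y\|_2^2+\omega^2.$$
Then on this interval
$$\|\e(s)\|_X\lesssim\sigma^{-4}\big(e^{-b(s-s_1)/8}\|\e(s_1)\|_X+\omega(s)\big).$$
\end{lemma}

\begin{proof}
By \eqref{MOD1}, $\beta=b+O(\sigma^2)$. By \eqref{PF2}, $b|\Lambda W|\lesssim|W'|+|W'''|$. So \eqref{WB} gives
\begin{gather*}
\|m\|_{H^1}\lesssim\sigma^{-1}\omega,\qquad|\Omega|\lesssim e^{-|y|/11}+\sigma^2\la\sigma y\ra^{-1-\alpha},\\
W^{p-1}\lesssim e^{-|y|/11}+\sigma^2\la y\ra^{-2},\qquad|W'|\lesssim\la y\ra^{-1}.
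\end{gather*}
We also use Hardy's inequality $\int\la y\ra^{-2}\e^2\lesssim\|\e\|_{\loc}^2+\|\e_y\|_2^2$, and $\|\e\|_\infty^4\leq4\int|\e|^3|\e_y|$. With \eqref{NL}, they yield
$$\|g\|_{H^1}^2+\|\e\|_\infty^4\lesssim\|\e_y\|_2^2+\omega^2.$$
For $c_1$ small, they also show that $\mathcal G=\int\mathfrak e$ satisfies
$$\tfrac14\|\e_y\|_2^2-C\omega^2\leq\mathcal G\leq\tfrac12\|\e_y\|_2^2.$$

Take $\phi=1$ in \eqref{EI}. The terms on the right are bounded by
\begin{gather*}
\int|\e_ym_y|+|gm|\lesssim\sigma^{-1}\omega(\|\e_y\|_2+\omega)\lesssim\sigma^2\|\e_y\|_2^2+\sigma^{-4}\omega^2,\\
\int|\tilde g\Omega|\lesssim\|\e\|_{\loc}^2+\sigma^3\int\la y\ra^{-2}\e^2+\sigma\|\e\|_\infty^5\lesssim\sigma^{1+\frac1{100}}\|\e_y\|_2^2+\omega^2.
\end{gather*}
Thus $\mathcal G_s+b\mathcal G\leq C\sigma^{-4}\omega^2$, and
\begin{equation}\label{GR}
\|\e_y(s)\|_2^2\lesssim e^{-b(s-s_1)}\|\e(s_1)\|_X^2+\sigma^{-5}\omega(s)^2.
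\end{equation}

Next let $\mathcal L=\|\e\|_{\dot H^{1/4}}^2$. From \eqref{EQ},
\begin{equation}\label{LF}
\mathcal L_s+\big(\tfrac12-2\sigma\big)\beta\mathcal L=2\big(|\partial_y|^{1/2}\e,\,m-g_y\big).
\end{equation}
The right-hand side is at most $C(\mathcal L^{1/2}+\|\e_y\|_2)(\|\e_y\|_2+\sigma^{-1}\omega)$. Hence
$$\mathcal L_s+\tfrac b4\mathcal L\leq C\sigma^{-1}\|\e_y\|_2^2+C\sigma^{-3}\omega^2.$$
Inserting \eqref{GR}, we get $\mathcal L(s)\lesssim\sigma^{-2}e^{-b(s-s_1)/4}\|\e(s_1)\|_X^2+\sigma^{-7}\omega(s)^2$.
\end{proof}

\section{Stability and universality of the self-similar dynamics}

From now on $\e=U-V_*$, and $a$, $\cX$, $\Xi$ refer to $W=V_*$. We keep the notation $w=U-Q_p$.

\subsection{Closing the bootstrap near the profile}

\begin{proposition}[Asymptotic stability]\label{STAB}
Let $R=|\log\sigma|^2$ and $0<d\leq e^{-2R}$. Let $u$ be any $H^1$ solution which is decomposed at time $s_1$, with $\|\e(s_1)\|_X\leq d$. Then the decomposition continues for all $s\geq s_1$, and
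\begin{equation}\label{BOOT}
\|\e(s)\|_X\leq\varrho(s):=d\,e^Re^{-b(s-s_1)/20}.
\end{equation}
\end{proposition}

\begin{proof}
Assume \eqref{BOOT} on $[s_1,s_2]$. There $\beta=b+O(e^{-R})$, so $\lambda$ cannot vanish for finite $s$. It therefore suffices to improve \eqref{BOOT} by a factor $2$. Observe that $e^{-cR}$ is smaller than any power of $\sigma$, and that $\int\e^6\lesssim e^{-4R}\varrho^2$.

We have $\cR(s_1)\leq d^2$. So Lemma \ref{RIGHT} gives
$$\int_{y>R}\e_y^2\lesssim\sigma^{-1}e^{-R/25}\varrho^2\lesssim e^{-R/30}\varrho^2.$$
For $y>R$ it follows that
$$|\e(y)|^3\leq3\|\e\|_4^2\|\e_y\|_{L^2(y>R)}\lesssim e^{-R/60}\varrho^3.$$
Since $2\nu<\frac1{180}$, we get $\cX\lesssim(e^{\nu R-R/180}+e^{-\nu R})\varrho\lesssim e^{-\nu R}\varrho$. As $b\ll\mu$, also $\Xi\lesssim e^{-\nu R}\varrho$.

Now $|a|+\Xi\ll b$. So \eqref{ODE2} gives
$$\frac d{ds}|a|\leq-b|a|+Cbe^{-\nu R}\varrho,\qquad|a(s_1)|\lesssim d.$$
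Hence $|a|\lesssim e^{-\nu R}\varrho$, and $\|\e\|_{\loc}\lesssim e^{-\nu R}\varrho$ by Proposition \ref{MOD}(1). We apply Lemma \ref{GLOB} with $\omega=Ce^{-\nu R}\varrho$ and obtain
$$\|\e(s)\|_X\leq C\sigma^{-4}e^{-\nu R}\varrho(s)\leq\tfrac12\varrho(s).$$
This closes the bootstrap.
\end{proof}

\subsection{Entering the self-similar regime}

\begin{proposition}\label{CAP}
Assume \eqref{H} and $u_0\neq0$. Suppose that
$$\|u_x(t)\|_2\geq\exp(\sigma^{-3/4})\|u_0'\|_2\quad\text{for some }t\in[0,T).$$
Then $u$ or $-u$ satisfies the assumption of Proposition \ref{STAB} at some time.
\end{proposition}

\begin{proof}
By scaling we may assume $\|u_0'\|_2=1$, so that $E(u_0)\leq\frac12$. In this proof $R=|\log\sigma|^3$.

\smallskip\noindent{\bf Step 1.} {\it A long interval with little dissipation.}
Let $t_+$ be the first time at which $\|u_x\|_2=\exp(\sigma^{-3/4})$. Let $t_-$ be the last time before $t_+$ at which $\|u_x\|_2=\sigma^{-1}$. On $[t_-,t_+]$,
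$$\cS(u(t))\leq\exp(\sigma^{1/4})\,\cS(u_0),\qquad E(u_0)\leq\sigma^2\|u_x(t)\|_2^2.$$
By Lemma \ref{VAR} we may assume that $u$ is decomposed there, with $\|w\|_{H^1}\leq\delta$. Let $J$ be the corresponding $s$-interval. On $J$ we have $\|u_x\|_2\sim\lambda^{\sigma-1}$ and $E(U)\leq C\sigma^2$. So \eqref{ENER} gives
\begin{equation}\label{LOW}
\sigma+\|w_y\|_2^2\lesssim\|w\|_{\loc}.
\end{equation}
By \eqref{DISS}, it follows that $|J|\lesssim\sigma^{-2}$.

For integers $0\leq k\leq\frac12\sigma^{-1/4}$, consider the first time in $J$ at which $\lambda=\lambda(t_-)\exp(-k\sigma^{-1/2})$. By \eqref{DISS}, some three consecutive such times $s_0<s_1<s_2$ satisfy
\begin{equation}\label{PIG}
\int_{s_0}^{s_2}\|w\|_{\loc}^2ds\lesssim\sigma^{1/4}.
\end{equation}
We have $\int_{s_1}^{s_2}\beta=\sigma^{-1/2}$ and $|\beta|\lesssim\|w\|_{\loc}$. By the Cauchy-Schwarz inequality,
\begin{equation}\label{LONG}
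s_2-s_1\gtrsim\sigma^{-5/4}.
\end{equation}
Since $\|w\|_{\loc}^2$ is Lipschitz, \eqref{PIG} implies $\|w\|_{\loc}^4\lesssim\sigma^{1/4}$ on $[s_0,s_2]$. Using \eqref{LOW} and \eqref{EXP}, we get on this interval
\begin{equation}\label{PW}
\|w\|_{\loc}+|\beta|+|a|\lesssim\sigma^{1/16},\qquad\|w\|_\infty+\|\e\|_\infty\lesssim\sigma^{1/64}.
\end{equation}

\smallskip\noindent{\bf Step 2.} {\it The radiation on the right becomes negligible.}
We apply Lemma \ref{RIGHT} on $[s_0,s_2]$ with $W=Q_p$. Let $\Psi=\int\phi w_y^2$. Since $\phi$ is increasing,
\begin{equation}\label{SUP}
\phi(y)w(y)^4\leq4\phi(y)\int_y^\infty w^2\int_y^\infty w_y^2\leq4\delta^2\Psi.
\end{equation}
Thus $\int\phi w^6\lesssim\delta^4\Psi$, and \eqref{R1} gives $\Psi\leq4\cR+Ce^{-R/25}$. Also by \eqref{SUP},
$$\int\phi'w^6\lesssim e^{-R/25}+\mathcal K\Psi,\qquad\mathcal K:=\int_{y>0}\frac{\phi'}\phi w^2\lesssim\sum_{z\in\mathbb Z\cap[0,R]}K_z.$$
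Here $\mathcal K\lesssim1$. By \eqref{KATO} and \eqref{PIG}, $\int_{s_0}^{s_2}\mathcal K\lesssim\delta^2R$. So \eqref{R2} becomes
$$\cR_s+(2-2\sigma)\beta\cR\leq C\mathcal K\cR+C'e^{-R/25},$$
and Gronwall's lemma gives
$$\cR(s)\leq Ce^{C\delta^2R}\Big[\Big(\frac{\lambda(s)}{\lambda(s_0)}\Big)^{2-2\sigma}+e^{-R/25}\int_{s_0}^s\Big(\frac{\lambda(s)}{\lambda(s')}\Big)^{2-2\sigma}ds'\Big].$$

Let $s^*\leq s_2$ be maximal with the property that $\lambda(s)\leq2\lambda(s')$ whenever $s_1\leq s'\leq s\leq s^*$. By the choice of $s_1$, we have $\lambda(s')\geq\lambda(s_1)$ for $s'\in[s_0,s_1]$. Hence, for $\delta$ small and $s\in[s_1,s^*]$,
$$\Psi(s)\lesssim e^{C\delta^2R}\big(\exp(-\sigma^{-1/2})+\sigma^{-2}e^{-R/25}\big)\lesssim e^{-R/30}.$$
With \eqref{SUP}, this gives $\|w\|_{L^\infty(y>R)}+\|w_y\|_{L^2(y>R)}\lesssim e^{-R/120}$. By \eqref{WB}, the same bound holds for $\e=w+Q_p-V_*$. Since $\|\e\|_X\lesssim1$, we conclude that $\cX\lesssim e^{-\nu R}$ on $[s_1,s^*]$.

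\smallskip\noindent{\bf Step 3.} {\it Convergence of the slow mode.}
By \eqref{PW}, Proposition \ref{MOD} applies on $[s_1,s_2]$ with $W=V_*$. Let $s_3=s_1+R^2$. By \eqref{PW} again, $\lambda$ varies by a factor $1+o(1)$ on $[s_1,s_3]$. So $s^*>s_3$, and $\Xi\lesssim e^{-\nu R}$ on $[s_3,s^*]$.

On $[s_3,s^*]$, Proposition \ref{MOD}(1) and \eqref{EXP} give
$$\|w\|_{\loc}\lesssim|a|+\sigma,\qquad(w,Q_p)=c_0(a+b)+o(\sigma).$$
We insert these and \eqref{BC} into \eqref{ENER}, and find $c_0a+Ca^2\geq-o(\sigma)$. Since $|a|$ is small, this forces $a\geq-b/4$. Therefore
$$\beta\geq b+a-\tfrac15|a|-C_0\Xi>0.$$
So $\lambda$ decreases on $[s_3,s^*]$, and $s^*=s_2$ by maximality.

By \eqref{ODE2}, the positive part of $|a|-Ce^{-\nu R}$ decays at least at the exponential rate $b$ on $[s_3,s_2]$. Let $s_4=(s_1+s_2)/2$. By \eqref{LONG},
$$\|\e\|_{\loc}\lesssim|a|+\Xi\lesssim e^{-\nu R}\qquad\text{on }[s_4,s_2].$$

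\smallskip\noindent{\bf Step 4.} {\it Convergence in $X$.}
Write $V_*-Q_p=v_1+v_2$, where $v_1$ is a smooth truncation at the scale $|y|\sim e^{2R}$. By \eqref{EXP} and \eqref{WB},
$$\|v_1\|_2^2\lesssim\sigma R\leq\delta^2,\qquad\|v_2'\|_2^2+\|v_2\|_6^6\lesssim e^{-3R}.$$
We have $\e=(w-v_1)-v_2$. The Gagliardo-Nirenberg inequality for $w-v_1$ gives
$$\int\e^6\lesssim\delta^4\|\e_y\|_2^2+e^{-3R}.$$
So Lemma \ref{GLOB} applies on $[s_4,s_2]$, with $\kappa=0$ and $\omega=Ce^{-\nu R}$. By \eqref{LONG},
$$\|\e(s_2)\|_X\leq C\sigma^{-4}e^{-\nu|\log\sigma|^3}\leq e^{-2|\log\sigma|^2},$$
which is the required bound.
\end{proof}

\subsection{Proof of Theorem \ref{MT}}
The case $u_0=0$ is trivial. If the growth assumed in Proposition \ref{CAP} never occurs, then (Global) holds by the blow-up criterion. Otherwise, up to a sign, \eqref{BOOT} holds for all large $s$. In this subsection the constants may depend on $p$ and $u_0$.

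\smallskip\noindent{\bf Step 1.} {\it Blow-up and convergence to the profile.}
By \eqref{MOD1}, $|\beta-b|+|\gamma-\gamma_*|\lesssim e^{-bs/20}$. Hence $\lambda\sim e^{-bs}$. So $t$ has a finite limit as $s\to\infty$, and this limit is $T$ because $\|u_x\|_2\sim\lambda^{\sigma-1}\to\infty$. Likewise $x(t)$ has a limit $x^*$, and
\begin{gather*}
T-t=\int_s^\infty\lambda^3=\frac{\lambda^3}{3b}\big(1+O(\lambda^{1/20})\big),\\
x^*-x(t)=\int_s^\infty(1+\gamma)\lambda=\frac{1+\gamma_*}b\,\lambda\big(1+O(\lambda^{1/20})\big).
\end{gather*}
By Lemma \ref{VS}, this means that $\lambda/\lambda^*=\rho$ and $(x^*-x(t))/\lambda^*=b_c^{-1}-y_1$, up to errors $O((T-t)^{1/60})$. Since $V',\Lambda V\in X$, \eqref{CV} follows from \eqref{BOOT}.

Under \eqref{H}, (Blow-up) is thus equivalent to $\|u_x(t)\|_2>\exp(\sigma^{-3/4})\|u_0'\|_2$ for some $t$. This is an open condition on $u_0$.

\smallskip\noindent{\bf Step 2.} {\it The singularity at time $T$.}
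By \eqref{PF}, $|\Lambda V|\lesssim\la y\ra^{-1-\alpha}$. So $|y|^\alpha V(y)=c_\pm+O(1/|y|)$ as $y\to\pm\infty$, for some constants $c_\pm$. If both vanished, we could pair \eqref{PF} with $V$ and get $\sigma b_c\|V\|_2^2=0$, which is absurd.

Translate so that $T=x^*=0$. Let $h=(c_+\mathbf 1_{x>0}+c_-\mathbf 1_{x<0})|x|^{-\alpha}$. It is the limit of $u_V(t)$ as $t\to0^-$, in the sense of tempered distributions. Both $u$ and $u_V$ satisfy $\|\partial_xf(u)\|_2\lesssim|t|^{-1+\sigma/3}$, which is integrable. By Duhamel's formula, $u(t)$ has an $L^2$ limit $u^*$, and
$$\|u^*-e^{t\partial_x^3}u(t)\|_2+\|h-e^{t\partial_x^3}u_V(t)\|_2\lesssim|t|^{\sigma/3}.$$
This bound is unchanged when $u$ and $u^*$ are replaced by $u_r(t,x)=r^\alpha u(r^3t,rx)$ and $r^\alpha u^*(rx)$. For fixed $t<0$, \eqref{CV} shows that $u_r(t)\to u_V(t)$ in $\dot H^{1/4}$ as $r\to0$. The Airy group preserves this norm, and $\dot H^{1/4}\subset L^4$. So on every bounded interval $I$,
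$$\limsup_{r\to0}\|r^\alpha u^*(r\,\cdot)-h\|_{L^2(I)}\lesssim|t|^{\sigma/3}.$$
Letting $t\to0$ proves (1).

\smallskip\noindent{\bf Step 3.} {\it The critical norm.}
The map $f:X\to H^1$ is locally Lipschitz. Hence so is $\mathcal I(v)=2(v',|\partial_y|^{2\sigma}f(v))$ on $X$. By \eqref{CP} and \eqref{CV},
$$\frac d{dt}\|u\|_{\dot H^\sigma}^2=\mathcal I(u)=\frac{\mathcal I(V+\e^*)}{\lambda^*(t)^3}=\frac{\mathcal I(V)+O(|t|^{1/60})}{3b_c|t|}.$$
This gives (2), with $C_V=\mathcal I(V)/(3b_c)\geq0$. If $C_V=0$, then $u$ is bounded in $\dot H^\sigma\subset L^{1/\alpha}$. Fatou's lemma then gives $V\in L^{1/\alpha}$, which contradicts $(c_+,c_-)\neq(0,0)$. \qed

\subsection{Proof of Theorem \ref{MT2} and Corollary \ref{COR}}
Let $u$ be as in Theorem \ref{MT2}. By Theorem \ref{MT}, $\cS(u(t))\leq\exp(\sigma^{1/4})\cS(u_0)$. So by Lemma \ref{VAR}, up to a sign, $u$ is decomposed for all $t\geq0$, with $\|w\|_{H^1}\leq\delta$. By \eqref{MASS}, $\lambda$ is bounded above and below, and hence $s\to\infty$ as $t\to\infty$.

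By Proposition \ref{DIS}, $\|w\|_{\loc}^2$ is integrable and Lipschitz. It therefore tends to $0$, and $w\rightharpoonup0$ in $H^1$. Since $|\cB(\mathbf w)|\lesssim\|w\|_{\loc}^2$, \eqref{AEQ} shows that $(w,Q_p)+\sigma M(Q_p)\log\lambda$ converges. Thus $\lambda$ has a limit $\lambda_\infty>0$. Finally, $\liminf M(U)\geq M(Q_p)$ by weak convergence, and $\liminf E(U)\geq E(Q_p)>0$ by \eqref{ENER}. Hence $\ME(u_0)=\ME(U)\geq\ME(Q_p)$. This proves Theorem \ref{MT2}.

Now let $\ME(u_0)<\ME(Q_p)$. By \eqref{GN}, $\cS(u(t))-\cS(Q_p)$ keeps a strict sign. If it is negative, then $u$ is bounded in $H^1$ and global. If it is positive, then $E(u_0)<\sigma\|u_x(t)\|_2^2$ for all $t$. In that case Theorem \ref{MT2} excludes $T=+\infty$, and (Blow-up) holds.

If $u_0\neq0$ and $E(u_0)\leq0$, then $\cS(u_0)>\cS(Q_p)$ by \eqref{GN}, which gives (1). For (2), the condition \eqref{H} holds because $\cS(Q_p)\to\|Q\|_2$ as $p\to5$. Moreover,
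$$\ME(\theta Q_p)=\big(\tfrac12-\alpha\theta^{p-1}\big)\theta^{2/\sigma}\cS(Q_p)^{2/\sigma}$$
is strictly decreasing for $\theta\geq1$. This proves Corollary \ref{COR}. \qed

\appendix
\section{Proof of Lemma \ref{LIN}}

We conjugate $\partial_yL$ to a skew-symmetric operator. Factorizations of this type for the linearized Schr\"odinger operators appear in \cite{CGNT}. The use of a transformed problem to obtain virial estimates goes back to \cite{Ma}; see also \cite{KMM}.

\smallskip\noindent{\bf Step 1.} {\it The transformation.}
Let $\Pi=Q'/Q=-\tanh2y$, and set
$$D_+=\partial_y+\Pi=Q^{-1}\partial_yQ,\qquad D_-=\partial_y-\Pi=Q\partial_yQ^{-1}.$$
Let $k\leq0$ be an integer, and view these as maps $H^{k+1}_\nu\to H^k_\nu$. We claim that $D_-$ is onto with kernel $\R Q$, and that $D_+$ is one-to-one with range $\{h:(h,Q)=0\}$.

The statements on the kernels are clear, and the range of $D_+$ is orthogonal to $Q$. For $k=0$, preimages are given by
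$$Q\int_0^y\frac hQ\qquad\text{and}\qquad\frac1Q\int_{-\infty}^yQh=-\frac1Q\int_y^\infty Qh.$$
Both are bounded pointwise by $Ce^{-|\cdot|}*|h|$, and $\nu<1$. For $k<0$, write $h=D_\pm h_1+h_2$ with $h_1,h_2\in H^{k+1}_\nu$ and argue by induction.

It follows that
$$\mathcal Th=D_-^2D_+^{-1}\big(h-c_0^{-1}(h,Q)P\big)$$
is bounded from $H^k_\nu$ onto $H^{k-1}_\nu$. Its kernel is spanned by $P$, $D_+Q=2Q'$ and $D_+(yQ)=2\Lambda_0Q$. The space $\{Q,Z_1,Z_2\}^\perp$ is a closed complement of this kernel. By the open mapping theorem,
\begin{equation}\label{A1}
\|\mathcal T\eta\|_{H^{-1}_\nu}\sim\|\eta-c_0^{-1}(\eta,Q)P\|_{H^0_\nu}\qquad\text{if }(\eta,Z_1)=(\eta,Z_2)=0.
\end{equation}

\smallskip\noindent{\bf Step 2.} {\it The conjugated operator.}
Let $q=1-\Pi^2=Q^4/3$, so that $\Pi'=-2q$ and $q'=4\Pi q$. Then $\partial_yL=-\partial_y^3+(1-15q)\partial_y-60\Pi q$. Define
\begin{align*}
A_0&=-\partial_y^3+(1-9q)\partial_y-6\Pi q,\\
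A_1&=-\partial_y^3+(1-3q)\partial_y-12\Pi q,\\
A_2&=-\partial_y^3+(1+3q)\partial_y+6\Pi q=-\partial_y^3+(1+Q^4)\partial_y+\tfrac12(Q^4)'.
\end{align*}
Comparing coefficients, with $(\Pi q)'=4q-6q^2$, we find
$$\partial_yLD_+=D_+A_0,\qquad D_-A_0=A_1D_-,\qquad D_-A_1=A_2D_-.$$
Since $(LP)'=\Lambda_0Q\in\ker\mathcal T$, this gives $\mathcal T\partial_yL=A_2\mathcal T$.

The operator $\mathcal A=e^{\nu y}A_2e^{-\nu y}$ satisfies
\begin{equation}\label{A2}
(\mathcal A\zeta,\zeta)=-3\nu\int\zeta_y^2-\nu\int(1-\nu^2+Q^4)\zeta^2,\qquad\zeta\in H^3.
\end{equation}
Both $\mathcal A$ and $\mathcal A^*$ are closed with domain $H^3$, and both are bounded below by \eqref{A2}. So they are isomorphisms from $H^3$ to $L^2$. By duality, $\|\mathcal A^{-1}z\|_2\sim\|z\|_{H^{-3}}$.

\smallskip\noindent{\bf Step 3.} {\it The Lyapunov functional.}
Let $\eta$ be as in (2). Set $z=e^{\nu y}\mathcal T\eta\in C(J,L^2)$ and $\tilde h=e^{\nu y}\mathcal Th$. Then
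$$z_s=\mathcal Az+\tilde h,\qquad\|\tilde h\|_{H^{-2}}\lesssim\|h\|_{H^{-1}_\nu}.$$
Applying \eqref{A2} to $\zeta=\mathcal A^{-1}z$, we get
$$\frac d{ds}\|\mathcal A^{-1}z\|_2^2\leq-\nu\|\mathcal A^{-1}z\|_2^2+C\|\tilde h\|_{H^{-2}}^2.$$
Next, $\mathcal A+\partial_y^3-3\nu\partial_y^2$ is of first order with bounded smooth coefficients, and $\partial_y^3$ is skew in $H^{-1}$. Using a frequency cut-off to justify the computation, and then interpolation,
\begin{align*}
\frac d{ds}\|z\|_{H^{-1}}^2&\leq-6\nu\|z\|_2^2+C\|z\|_2\big(\|z\|_{H^{-1}}+\|\tilde h\|_{H^{-2}}\big)\\
&\leq-\nu\|z\|_2^2+C\|z\|_{H^{-3}}^2+C\|\tilde h\|_{H^{-2}}^2.
\end{align*}
Hence $\mathcal N(\eta)=\|z\|_{H^{-1}}^2+C_2\|\mathcal A^{-1}z\|_2^2$ satisfies (2) if $C_2$ is large. It is equivalent to $\|z\|_{H^{-1}}^2$, so (1) follows from \eqref{A1}. \qed

\begin{thebibliography}{99}

\bibitem{BDKM} J. L. Bona, V. A. Dougalis, O. A. Karakashian and W. R. McKinney, \emph{Conservative, high-order numerical schemes for the generalized Korteweg-de Vries equation}, Philos. Trans. Roy. Soc. London Ser. A 351 (1995), 107--164.

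\bibitem{BSS} J. L. Bona, P. E. Souganidis and W. A. Strauss, \emph{Stability and instability of solitary waves of Korteweg-de Vries type}, Proc. Roy. Soc. London Ser. A 411 (1987), 395--412.

\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi and T.-P. Tsai, \emph{Spectra of linearized operators for NLS solitary waves}, SIAM J. Math. Anal. 39 (2007), 1070--1111.

\bibitem{CK} S. J. Chapman, M. Kavousanakis, E. G. Charalampidis, I. G. Kevrekidis and P. G. Kevrekidis, \emph{Self-similar blow-up solutions in the generalized Korteweg-de Vries equation: spectral analysis, normal form and asymptotics}, arXiv:2310.13770.

\bibitem{C} V. Combet, \emph{Construction and characterization of solutions converging to solitons for supercritical gKdV equations}, Differential Integral Equations 23 (2010), 513--568.

\bibitem{DM} D. B. Dix and W. R. McKinney, \emph{Numerical computations of self-similar blow-up solutions of the generalized Korteweg-de Vries equation}, Differential Integral Equations 11 (1998), 679--723.

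\bibitem{FLP} L. G. Farah, F. Linares and A. Pastor, \emph{The supercritical generalized KdV equation: global well-posedness in the energy space and below}, Math. Res. Lett. 18 (2011), 357--377.

\bibitem{JLZ} J. Jin, Z. Lin and C. Zeng, \emph{Dynamics near the solitary waves of the supercritical gKDV equations}, arXiv:1804.07664.

\bibitem{Ka} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg-de Vries equation}, Adv. Math. Suppl. Stud. 8 (1983), 93--128.

\bibitem{KPV} C. E. Kenig, G. Ponce and L. Vega, \emph{Well-posedness and scattering results for the generalized Korteweg-de Vries equation via the contraction principle}, Comm. Pure Appl. Math. 46 (1993), 527--620.

\bibitem{KP} C. Klein and R. Peter, \emph{Numerical study of blow-up in solutions to generalized Korteweg-de Vries equations}, arXiv:1307.0603.

\bibitem{K} H. Koch, \emph{Self-similar solutions to super-critical gKdV}, Nonlinearity 28 (2015), 545--575.

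\bibitem{KMM} M. Kowalczyk, Y. Martel and C. Mu\~noz, \emph{Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes}, J. Eur. Math. Soc. 24 (2022), 2133--2167.

\bibitem{L1} Y. Lan, \emph{Stable self-similar blow-up dynamics for slightly $L^2$-supercritical generalized KdV equations}, Comm. Math. Phys. 345 (2016), 223--269; arXiv:1503.02712.

\bibitem{L2} Y. Lan, \emph{Blow-up solutions for $L^2$-supercritical gKdV equations with exactly $k$ blow-up points}, arXiv:1602.08617.

\bibitem{Li} Z. Li, \emph{On stability of self-similar blowup for mass supercritical NLS}, arXiv:2304.02078; and \emph{Mode stability for self-similar blowup of slightly supercritical NLS}, I and II, preprints.

\bibitem{Ma} Y. Martel, \emph{Linear problems related to asymptotic stability of solitons of the generalized KdV equations}, SIAM J. Math. Anal. 38 (2006), 759--781.

\bibitem{MM1} Y. Martel and F. Merle, \emph{A Liouville theorem for the critical generalized Korteweg-de Vries equation}, J. Math. Pures Appl. 79 (2000), 339--425.

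\bibitem{MM2} Y. Martel and F. Merle, \emph{Stability of blow-up profile and lower bounds for blow-up rate for the critical generalized KdV equation}, Ann. of Math. 155 (2002), 235--280.

\bibitem{MM3} Y. Martel and F. Merle, \emph{Blow up in finite time and dynamics of blow up solutions for the $L^2$-critical generalized KdV equation}, J. Amer. Math. Soc. 15 (2002), 617--664.

\bibitem{MMR1} Y. Martel, F. Merle and P. Rapha\"el, \emph{Blow up for the critical generalized Korteweg-de Vries equation I: dynamics near the soliton}, Acta Math. 212 (2014), 59--140.

\bibitem{MMR3} Y. Martel, F. Merle and P. Rapha\"el, \emph{Blow up for the critical gKdV equation III: exotic regimes}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 14 (2015), 575--631.

\bibitem{MP} Y. Martel and D. Pilod, \emph{Continuum of finite point blowup rates for the critical generalized Korteweg-de Vries equation}, arXiv:2601.20801.

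\bibitem{M} F. Merle, \emph{Existence of blow-up solutions in the energy space for the critical generalized KdV equation}, J. Amer. Math. Soc. 14 (2001), 555--578.

\bibitem{MRS} F. Merle, P. Rapha\"el and J. Szeftel, \emph{Stable self-similar blow-up dynamics for slightly $L^2$ super-critical NLS equations}, Geom. Funct. Anal. 20 (2010), 1028--1071.

\bibitem{PW} R. L. Pego and M. I. Weinstein, \emph{Asymptotic stability of solitary waves}, Comm. Math. Phys. 164 (1994), 305--349.

\bibitem{S} N. Strunk, \emph{Well-posedness for the supercritical gKdV equation}, Commun. Pure Appl. Anal. 13 (2014), 527--542.

\bibitem{W} M. I. Weinstein, \emph{Nonlinear Schr\"odinger equations and sharp interpolation estimates}, Comm. Math. Phys. 87 (1983), 567--576.

\end{thebibliography}

\end{document}
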